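\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\bN}{\overline{\mathcal N}}
\newcommand{\bF}{\overline F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sM}{\mathsf M}
\newcommand{\sL}{\mathsf L}
\newcommand{\bS}{\mathbb S}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Cov}{\operatorname{Cov}}
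\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\av}[1]{[\![#1]\!]}

\title{Large-time behavior of the hyperbolic $\Phi^4_3$ model: relaxation uniform in the lattice spacing, from weak to strong damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the renormalized cubic wave equation on the three-dimensional torus, with damping $1/\tau$ and space-time white noise, regularized on a lattice. For every coupling constant and every mass we prove exponential relaxation in $L^2$ of the Gibbs measure, with constants that do not depend on the lattice spacing. The relaxation time is of exact order $\max(\tau,1/\tau)$. As a consequence, all continuum limits of the stationary dynamics are exponentially mixing. Estimates of this kind were known in two dimensions, where they rest on lower bounds for the Hessian of the energy. In three dimensions the force itself has diverging variance. The proof uses one hypocoercive cross term for each scale, with tuned exponents, and shows that the divergent part of the force averages out in time.
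\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On the unit torus of dimension three, consider a real scalar field with a quartic self-interaction, in contact with a heat bath at temperature $1$. Formally it obeys the hyperbolic $\Phi^4_3$ model
\begin{equation}\label{formal}
\partial_t^2\phi+\tfrac1\tau\,\partial_t\phi+(1-\Delta)\phi+\lambda\phi^3+(a-\infty)\phi\ =\ \sqrt{2/\tau}\ \dot{\mathcal W},
\end{equation}
where $\dot{\mathcal W}$ is a space-time white noise, $\lambda>0$ is the coupling, $a\in\R$ is a mass parameter and $\tau>0$ is the damping time.

To give a meaning to \eqref{formal} we use the lattice $\T_\eps=(\eps\Z/\Z)^3$, with $1/\eps$ an even integer. We write $\int=\eps^3\sum_{\T_\eps}$ and endow $H=\R^{\T_\eps}$ with the scalar product $(u,u')=\int uu'$ and its norm $|u|$. With $\Delta$ the nearest-neighbor Laplacian, we set
\[
\Omega=(1-\Delta)^{1/2},\qquad C_s=(\Omega^2+s)^{-1},
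\]
and we identify $C_s$ with its convolution kernel. The renormalized energy is
\[
U(\phi)=\frac12|\Omega\phi|^2+\int\Big(\frac\lambda4\phi^4+\frac12\big(a-3\lambda C_0(0)+b\big)\phi^2\Big),\qquad b=6\lambda^2\int C_0(x)^3 .
\]
The usual counterterms $C_0(0)$ and $b$ diverge as $1/\eps$ and $\log(1/\eps)$. Equation~\eqref{formal} becomes
\begin{equation}\label{sde}
d\phi=v\,dt,\qquad dv=-\nabla U(\phi)\,dt-\tfrac1\tau v\,dt+\sqrt{2/\tau}\,d\mathcal W,
\end{equation}
with $\mathcal W$ a standard Brownian motion in $H$. Its equilibrium is $\mu\otimes\cM$, where $\mu\propto e^{-U}$ is the lattice $\Phi^4_3$ measure and $\cM$ is the standard Gaussian measure of $H$. Densities with respect to the equilibrium solve the kinetic Fokker--Planck equation
\begin{equation}\label{kfp}
\partial_th+L_\tau h=0,\qquad L_\tau=\tfrac1\tau A^*A+B,\qquad A=\nabla_v,\qquad B=(v,\nabla)-(\nabla U,\nabla_v).
\end{equation}
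Here $\nabla=\nabla_\phi$ and $A^*=v-\nabla_v$. We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and scalar product of $\cH=L^2(\mu\otimes\cM)$, and by $\cH_0$ the subspace of functions with zero mean.

The model was proposed in \cite{RSS} under the name of canonical stochastic quantization. For its parabolic counterpart, the rate of relaxation is well understood: Bauerschmidt and Dagallier \cite{BD} proved a logarithmic Sobolev inequality for $\mu$, uniformly in $\eps$, in dimensions two and three. For the wave equation the theory is essentially two-dimensional. There, global dynamics were built in \cite{GKOT}, and ergodicity was proved by Tolomeo \cite{To}, who also explains why the strong Feller property fails.

The closest work to ours is by Barashkov, Di Ges\`u and Laarne \cite{BDL}. Building on \cite{CLW}, they prove exponential decay in $L^2$, uniformly in the lattice spacing, for the two-dimensional $\Phi^4$ and sine-Gordon models. Their criterion requires exponential tails for the bottom of the spectrum of $\Hess U$. Li and Lu \cite{LL} use the Polchinski flow to obtain entropic hypocoercivity for the lattice sine-Gordon model. In dimension three, Bringmann, Deng, Nahmod and Yue \cite{BDNY} proved the invariance of the Gibbs measure for the equation without damping or noise. The spectral gap of \cite{LiuLu} concerns a degenerate noise, for which no renormalization is needed. To our knowledge, no ergodicity or mixing statement that survives the removal of the cut-off was available for \eqref{formal}.

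We track the dependence on $\tau$ over its whole range, as in the analysis of the Vlasov--Poisson--Fokker--Planck system by Herda and Rodrigues \cite{HR}. They keep the cross term of the hypocoercive method explicit and weight it by powers of the singular parameter. They then choose the exponents so that the nonlinear force is absorbed uniformly in that parameter. Our cross terms also involve tuned exponents, with the length scale as the parameter.

\subsection*{Main results}

Our first result covers all couplings, all masses and all values of the damping.

\begin{theorem}[Uniform relaxation; $0<\tau<\infty$]\label{main}
For any $\lambda>0$ and $a\in\R$ there exist positive constants $\theta_0$ and $K$ such that, for any $\eps$ and any $\tau>0$,
\begin{itemize}
\item every solution of \eqref{kfp} with $h_0\in\cH_0$ satisfies, for all $t\ge0$,
\[
\|h(t)\|\ \le\ e^{\pi/2}\,e^{-\theta_0\min(\tau,1/\tau)\,t}\,\|h_0\|\,;
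\]
\item there is a nonzero $h_0\in\cH_0$ for which $\|h(t)\|\ge(1-K\min(\tau,1/\tau)\,t)\,\|h_0\|$ for all $t\geq0$.
\end{itemize}
\end{theorem}

For the second result, extend lattice fields to the torus $\T^3$ by trigonometric interpolation.

\begin{corollary}[Continuum limits; $\eps\to0$]\label{cor}
Fix $\lambda$, $a$ and $\tau$. The laws of the stationary fields $(\phi_t)_{t\in\R}$ given by \eqref{sde} are tight in $C(\R;H^{-2}(\T^3))$. Under any limit law,
\[
|\Cov(Y_-,Y_+)|\ \le\ e^{\pi/2}\,e^{-\theta_0\min(\tau,1/\tau)\,t}\,\big(\operatorname{Var}Y_-\ \operatorname{Var}Y_+\big)^{1/2}
\]
for all $t\ge0$ and all square integrable functionals $Y_-$ of $(\phi_{t'})_{t'\le0}$ and $Y_+$ of $(\phi_{t'})_{t'\ge t}$.
\end{corollary}

The difficulty specific to dimension three is that the force, even when tested against a fixed smooth function, has a variance of order $b\sim\log(1/\eps)$. A toy model, which plays no role in the proofs, shows what is at stake. A slow mode coupled to a bath of fast ones behaves like a solution of
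\[
X''+X'+X+\int_0^tk(t-t')X'(t')\,dt'=0,
\]
where $k$ is the time correlation of the force, so that $k(0)\sim b$. If $k(t)=b\,e^{-t}$, the decay rate is of order $1/b$ and vanishes with $\eps$. If instead the modes of frequency $N$ decorrelate in time $1/N$, then $k(t)\sim\log\frac1{t+\eps}$ for small $t$, and this singularity is integrable. We therefore expect that static inequalities for $\mu$ are not enough. Our proof uses the scarcity of three-wave resonances.

\subsection*{Perspectives}

\subsubsection*{Continuum dynamics} We do not prove that the limit in Corollary~\ref{cor} is unique or Markovian. This calls for a version of the local theory of \cite{BDNY} on the lattice and with noise. No such theory is used here.

\subsubsection*{Large volumes} Our constants depend on the size of the torus, because large fields are cut off globally in space. In view of \cite{BD}, one may hope for uniformity in the volume throughout the high-temperature phase.

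\subsubsection*{Other initial data} Initial laws that are singular with respect to the equilibrium are not covered.

\subsection*{Outline}
Section~\ref{s:strategy} fixes notation and describes the method. Section~\ref{s:gibbs} collects estimates on $\mu$ and its tilts, and Section~\ref{s:force} identifies the force at each scale. In Section~\ref{s:free} we average its cubic part along free waves, and in Section~\ref{s:time} we transfer this to the nonlinear dynamics. The cross terms are built in Section~\ref{s:momentum} and summed in Section~\ref{s:unit}. The last section concludes the proofs of both results.

\section{Strategy}\label{s:strategy}

The operator $L_\tau$ is maximal accretive, with core $C_c^\infty$ \cite{HN}. By a theorem of Wei \cite{Wei}, if a maximal accretive operator $L$ satisfies $\|(L+i\omega)h\|\ge c\|h\|$ for all $h$ in its domain and all $\omega\in\R$, then $\|e^{-tL}\|\le e^{\pi/2-ct}$. The dependence on $\tau$ is recovered at the very end. So we consider $h\in\cH_0$, equal to a constant plus a function in $C_c^\infty$, with
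\begin{equation}\label{res}
(L_1+i\omega)h=f,\qquad \fd:=\|Ah\|+\|f\|,
\end{equation}
and we aim at bounding $\|h\|$ by a multiple of $\fd$.

As in \cite[Section~9]{HR}, introduce the moments
\[
n=\int h\,d\cM,\qquad j=\int vh\,d\cM,\qquad \bS=\int(v\otimes v-\mathrm I)h\,d\cM .
\]
An expansion in Hermite polynomials gives $\|h-n\|+\|j\|+\|\bS\|\le4\fd$, tensors being measured in Hilbert--Schmidt norm. With $\nabla^*F=(F,\nabla U)-\operatorname{div}F$, the moments solve a continuity equation and a momentum equation,
\begin{equation}\label{moments}
i\omega n-\nabla^*j=\int f\,d\cM,\qquad (1+i\omega)j+\nabla n-\nabla^*\bS=\int vf\,d\cM .
\end{equation}
A cross term $\langle j,F\rangle$ amounts to testing the second equation against a vector field $F(\phi)$. This yields
\begin{equation}\label{cross}
|\langle n,\nabla^*F\rangle-\langle\bS,\nabla F\rangle|\ \le\ 5\,(1+|\omega|)\,\fd\,\|F\| .
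\end{equation}
The classical choice \cite{DMS,CLW} is essentially $F=\nabla(\nabla^*\nabla)^{-1}n$, and bounding $\nabla F$ then requires information on $\Hess U$. We split $n$ into spectral bands and, for each band, we solve $\nabla^*F=n$ only for a blurred version of the field. The error is the part of the force carried by finer scales. It is not small in $L^2$, but its time averages are.

\medskip\noindent\emph{Scales.}
They are defined by Eldan's stochastic localization \cite{El}, in the form of \cite{EM}. Let $\phi\sim\mu$, $v\sim\cM$ and a standard Brownian motion $(\xi_s)$ in $H$ be independent, and set $y_s=s\phi+\xi_s$. Given $(y_r)_{r\le s}$, the law of $\phi$ is $\mu_{s,y_s}$, where
\[
\mu_{s,y}\ \propto\ e^{-s|\phi|^2/2+(y,\phi)}\,\mu .
\]
We write $\E_s$ and $\Cov_s$ for the conditional expectation and covariance, and $m_s$ and $\Gamma_s$ for the mean and covariance of $\mu_{s,y}$. The dependence on $y$ is left implicit. The process $W_s=y_s-\int_0^sm_r\,dr$ is a Brownian motion, and for any polynomial $Y(\phi)$
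\begin{equation}\label{loc}
d\,\E_sY=(\Cov_s(Y,\phi),dW_s),\qquad \E_sY\to Y\quad\text{as }s\to\infty .
\end{equation}
The process may also be started from any pair $(s,y)$. The parameter $s$ corresponds to the frequency $\sqrt s$.

\medskip\noindent\emph{Conventions.}
Constants $K$, and those implicit in $\lesssim$, never depend on $\eps$, $\tau$ or $\omega$. The letter $K_0$ stands for numerical exponents. Both may change from line to line. The norm of $L^p$ of the probability space is $\|\cdot\|_p$, and spatial norms are $\|\cdot\|_{L^q}$. For operators, $|\cdot|$ is the Hilbert--Schmidt norm. At scale $s$ we write
\[
Y\prec x\qquad\text{when}\qquad \|Y\|_p\le K\,(p\log s)^{K_0}\,x\quad\text{for all }p\ge2 .
\]
Let $(e_k)$ be the real Fourier basis, so that $\Omega e_k=\Omega_ke_k$ and $\|e_k\|_{L^\infty}\le\sqrt2$. Let $P_N$ be the projection on $\{\Omega_k\le N\}$. We use freely the standard bounds $\tr P_N\lesssim N^3$, $\|u\|_{L^\infty}\lesssim|\Omega^2u|$ and, for $s\ge1$ and $1\le q<3$,
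\[
0\le C_s\le C_0\lesssim\frac1{\eps+|x|},\qquad \|C_s\|_{L^q}\lesssim s^{\frac12-\frac3{2q}},\qquad C_0-C_s\le c_s:=(C_0-C_s)(0)\lesssim\sqrt s .
\]
We also need the following consequence of H\"older's inequality:
\begin{equation}\label{sq}
|u^2-u'^2|\ \le\ |u-u'|^{1/2}\,(\|u\|_{L^6}+\|u'\|_{L^6})^{3/2}.
\end{equation}

\section{The Gibbs measure}\label{s:gibbs}

Let $G_s(x-x')$ be the covariance of $\mu_{s,0}$. We rely on four known facts.
\begin{enumerate}
\item[(F1)] For all $s\ge0$ and all $y$, $0\le\Gamma_s(x,x')\le G_s(x-x')$. This is the inequality of Ding, Song and Sun \cite{DSS}; see \cite[Section~2]{BD}.
\item[(F2)] One has $G_s\le G_0$ by Griffiths' inequality, and $\int G_0\lesssim1$ on a fixed torus; see \cite[Section~1]{BD} and \cite{GH}.
\item[(F3)] If $\int u=0$, then $\E\,e^{(u,\phi)}\le e^{(u,(-\Delta)^{-1}u)/2}$. This is Gaussian domination \cite{FSS}, for which we took $1/\eps$ even.
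\item[(F4)] The skeleton inequalities of \cite{BFS} hold; see \cite[Proposition~4.3]{BD}. With $\delta_0$ the unit of convolution, powers taken pointwise, and
\[
\Sigma=\big(3\lambda(G_s(0)-C_0(0))+a+b\big)\delta_0-6\lambda^2G_s^3,
\]
they read
\[
-54\lambda^3\,C_s*G_s*\big(G_s\,(G_s^2*G_s^2)\big)\ \le\ G_s-C_s+C_s*G_s*\Sigma\ \le\ 0 .
\]
\end{enumerate}

The next lemma follows \cite{BFS,BD}. We include the argument because we need the exponents.

\begin{lemma}\label{l:two}
There is $s_0\ge10$ such that, for $s\ge s_0$,
\[
\|G_s-C_s\|_\sharp:=s^{3/2}\|G_s-C_s\|_{L^1}+\|G_s-C_s\|_{L^\infty}\lesssim1 .
\]
\end{lemma}

\begin{proof}
Assume first that $\|G_s-C_s\|_\sharp\le\sqrt s$. Then $G_s$ obeys the same $L^q$ bounds as $C_s$, and so
\begin{equation}\label{sharp}
\|u*G_s\|_\sharp\lesssim s^{1/2}\|u\|_{L^1}+s^{-1/4}|u|,\qquad \|C_s*G_s\|_\sharp\lesssim s^{-1/2}.
\end{equation}
Put $\Sigma'=C_s^3-\delta_0\int C_s^3$. We have $\|G_s^3-C_s^3\|_{L^1}\lesssim1$ and $\int(C_0^3-C_s^3)\lesssim c_s$, hence $\|\Sigma+6\lambda^2\Sigma'\|_{L^1}\lesssim\sqrt s$. Young's inequality gives $\|G_s(G_s^2*G_s^2)\|_{L^1}\le\|G_s\|_{L^{5/2}}^5\lesssim1$.

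The increment $C_s(\cdot-x)-C_s$ is $O(|x|s^{-1/2})$ in $L^1$ and $O(|x|^{1/2})$ in $L^2$. Therefore $C_s*\Sigma'$ is $O(s^{-1/2})$ in $L^1$ and $O(1)$ in $L^2$. Now (F4) and \eqref{sharp} give $\|G_s-C_s\|_\sharp\lesssim1$.

For fixed $\eps$ this norm is continuous in $s$, and $G_s-C_s=O(s^{-2})$ as $s\to\infty$. A continuity argument removes the assumption.
\end{proof}

Large fields are measured through
\[
\|u\|_*=\sup_{q\ge2}q^{-1/2}\|u\|_{L^q},\qquad w_s=1+s^{-1/2}\|m_s\|_*^2 .
\]

\begin{proposition}[Tilted measures]\label{p:tilt}
The following holds for all $s\ge0$ and $y\in H$.
\begin{enumerate}
\item $\|\Gamma_s\|_\op\le(1+s)^{-1}+K(1+s)^{-3/2}$ and $\sup_x|\Gamma_s(x,\cdot)|\lesssim(1+s)^{-1/4}$.
\item Under $\mu_{s,y}$ one has $\operatorname{Ent}(u^2)\lesssim(1+s)^{-1}\E_s|\nabla u|^2$. For functions with values in a Euclidean space and $p\ge2$,
\begin{equation}\label{lp}
\|Y-\E_sY\|_p\lesssim\sqrt p\,(1+s)^{-1/2}\|\nabla Y\|_p .
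\end{equation}
\item Let $\sigma\ge s_0$, $\phi\sim\mu_{s,y}$ and let $\xi\sim\cM$ be independent of $\phi$. The density $e^{-U_\sigma}$ of $\phi+\sigma^{-1/2}\xi$ satisfies
\begin{equation}\label{hess}
\tfrac14\min(\Omega^2+s,\sigma)-K\sqrt\sigma\ \le\ \Hess U_\sigma\ \le\ \sigma .
\end{equation}
\item For $r\ge\max(s,1)$,
\begin{equation}\label{orl}
\E_s\exp\big(\|m_r-m_s\|_*^2/(K\sqrt r)\big)\le2 .
\end{equation}
In particular $\E_sw_r^p\lesssim_pw_s^p$ if $s\geq1$, and $w_r\prec1$ for the process started at $(0,0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Use (F1) together with Lemma~\ref{l:two} if $s\ge s_0$. If $s\le s_0$, use (F2) and the bound $\|G_0\|_{L^2}\lesssim1$, which follows from (F2) and (F3).

(2) This is the multiscale criterion of \cite{BB,BD}, in the form of \cite{CE}. Run the localization from $(s,y)$ with $\phi$ distributed according to the probability measure $u^2\mu_{s,y}$. Let $m'_r$ be the conditional mean of $\phi$, and $\mathrm e(r)$ the expected entropy of its conditional law relative to $\mu_{r,y_r}$. By Girsanov's formula, $-\mathrm e'(r)=\frac12\E|m'_r-m_r|^2$.

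Since (1) holds for every $y$, it bounds the Hessian of the log-Laplace transform of $\mu_{r,y_r}$. The entropy inequality then gives
\[
-\mathrm e'(r)\le\big((1+r)^{-1}+K(1+r)^{-3/2}\big)\,\mathrm e(r).
\]
Thus $(1+s)\mathrm e(s)\lesssim(1+r)\mathrm e(r)$. By the Bakry--\'Emery criterion \cite{BGL}, the upper limit of $(1+r)\mathrm e(r)$ as $r\to\infty$ is at most $2\E_s|\nabla u|^2$. Estimate \eqref{lp} follows from the moment bound of \cite{AS}, applied to $|Y-\E_sY|$, and from the Poincar\'e inequality.

(3) Splitting $u=u_+-u_-$ and using (F1),
\[
(u,\Gamma_ru)\le(u_+,G_ru_+)+(u_-,G_ru_-)\le\tfrac12\Big(|u|^2\!\int G_r+(u,G_ru)\Big).
\]
So $\Gamma_r\le\frac12(r^{-1}+C_r)+Kr^{-3/2}$ as quadratic forms when $r\geq s_0$. It remains to note that $\Hess U_\sigma(z)=\sigma-\sigma^2\Gamma_{s+\sigma}$, the covariance being taken at the field $y+\sigma z$.

(4) By \eqref{loc} and (1), $u=m_r-m_s$ is at each point a martingale with bracket $O(\sqrt r)$. Hence $I=\int\exp(u^2/(K\sqrt r))$ has expectation at most $2$. Jensen's inequality gives $\|u\|_{L^q}^2\lesssim\sqrt r\,(q+\log I)$, and \eqref{orl} follows.
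\end{proof}

Combining (F3) with \eqref{lp} for the constant mode, we obtain under $\mu$
\begin{equation}\label{lin}
\|(u,\phi)\|_p\lesssim\sqrt p\ |\Omega^{-1}u| .
\end{equation}

\section{The renormalized force}\label{s:force}

We set
\[
\cN=\nabla U-\Omega^2\phi,\qquad \cN_s=\E_s\cN,\qquad D_s=C_s-\Gamma_s,\qquad \Xi_s=D_sC_s^{-1},\qquad q_s=3\lambda(m_s^2-c_s),
\]
and $d_s(x)=D_s(x,x)$. By (F1) and Lemma~\ref{l:two}, $d_s\ge-K$ for $s\geq s_0$.

Under $\mu_{s,y}$, integration by parts gives three facts about the vector $C_s^{-1}\phi+\cN-y$. Its mean is zero, its covariance with $\phi$ is the identity, and its own covariance is $s+\E_s\Hess U$. The first two facts and \eqref{loc} give
\begin{equation}\label{ibp}
m_s=C_s(y-\cN_s),\qquad \Cov_s((\cN,e),\phi)=\Xi_se,\qquad d(\cN_s,e)=(\Xi_se,dW_s).
\end{equation}
The third then gives, functions acting by multiplication,
\begin{equation}\label{ric}
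Q_s:=C_s^{-1}D_sC_s^{-1}=q_s-3\lambda d_s+a+b-\E_s\int_s^\infty\Xi_r^*\Xi_r\,dr .
\end{equation}
We show that the last integral cancels $b$, whatever $y$ is. The same mechanism produces this counterterm in the variational method of \cite{BG}.

\begin{proposition}\label{p:static}
For all $s\ge s_0$, $y\in H$ and $e\in H$,
\begin{gather}
\|D_s\|_\op\lesssim s^{-3/2}\,w_s\log s,\qquad |D_s|\lesssim s^{-3/8}w_s^{3/2},\label{D}\\
|\Xi_se-C_s(q_se)|\lesssim s^{-5/8}\,w_s^3\,|\Omega^2e| .\label{Xi}
\end{gather}
\end{proposition}

\begin{proof}
Let $X$ be the least constant, not smaller than $2$, for which \eqref{Xi} holds for all $s\ge s_0$, $y$ and $e$. We first check that it is finite. With constants depending on $\eps$, \eqref{ibp} and \eqref{lp} give $\|\Xi_r\|_\op=O((1+|m_r|^2)/r)$. Then \eqref{ric} gives $\|Q_s-q_s\|_\op=O(w_s^2)$, and $\Xi_s=C_sQ_s$.

We shall prove $X\lesssim\log^3X$. Fix $(s,y)$, start the localization there, and put $Y=Xsw_s$ and $\ell=\log(Xs)$.

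\smallskip
\emph{Step 1, Cancellation of the counterterm.}
For $r\ge s$ we have $|\Xi_re|\lesssim Xr^{-1/2}w_r^3|\Omega^2e|$. Taking $e=1$ and using Lemma~\ref{l:two}, we get $\iint(G_r-\Gamma_r)\lesssim Xr^{-3/2}w_r^3$. Moreover $0\le G_r-\Gamma_r\le G_r\lesssim(\eps+|x-x'|)^{-1}$. Separating the region where $G_r\le r^{3/4}$ from its complement, we deduce
\begin{equation}\label{HS}
|D_r|^2\lesssim Xr^{-3/4}w_r^3 .
\end{equation}

Let $g_s$ be an independent centered Gaussian field with covariance $C_0-C_s$, and let $g_r=g_s+\int_s^rC_{r'}\,dW_{r'}$. Then $g_r$ is Gaussian with covariance $C_0-C_r$, and
\[
m_r-g_r=m_s-g_s-\int_s^rD_{r'}\,dW_{r'} .
\]
In each fixed $L^p$, $|m_r-g_r|$ is therefore $O(Y^2r^{1/8})$, and $\|m_r\|_{L^6}+\|g_r\|_{L^6}$ is $O(Yr^{1/4})$. From \eqref{sq} and the definition of $X$,
\[
\big\|\Xi_re-3\lambda C_r\big((g_r^2-c_r)e\big)\big\|_2\lesssim Y^3r^{-9/16}|\Omega^2e| .
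\]
If $|\Omega^2e|=|\Omega^2e'|=1$, Wick's formula now yields
\[
\E_s(\Xi_re,\Xi_re')=\iint k_r(x-x')e(x)e'(x')+O(Y^6r^{-17/16}),
\]
where
\[
k_r(x)=18\lambda^2(C_r*C_r)(x)\,(C_0-C_r)(x)^2=6\lambda^2\,\partial_r\big[(C_0-C_r)(x)^3\big].
\]
The kernel $k_r$ is even and $\int k_r|x|^2\lesssim r^{-2}$. So the double integral equals $(e,e')\int k_r+O(r^{-2})$.

For $R\geq s$ let $b_R=6\lambda^2\int(C_0-C_R)(x)^3$. Then $0\le b_R\lesssim\log R$ and $\int_R^\infty\!\int k_r\,dr=b-b_R$. Inserting this into \eqref{ric}, we obtain for all $e,e'$
\begin{equation}\label{ric2}
\begin{aligned}
(e,Q_se')={}&\big(e,(q_s-3\lambda d_s+a+b_R)e'\big)-\E_s\int_s^R(\Xi_re,\Xi_re')\,dr\\
&+O\big(Y^6R^{-1/16}|\Omega^2e|\,|\Omega^2e'|\big).
\end{aligned}
\end{equation}

\smallskip
\emph{Step 2, One-sided bounds.}
When $e=e'$ the integral in \eqref{ric2} is nonnegative. Take $e=e'=C_su$ with $|u|=1$, and $R=Y^{128}$. Then $|e|\le1/s$ and $\|e\|_{L^\infty}\lesssim s^{-1/4}$. H\"older's inequality, with $m_s$ in $L^q$ for $q=2+\log s$, gives $\int m_s^2e^2\lesssim s^{-2}\|m_s\|_*^2\log s$. Hence
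\begin{equation}\label{one}
(u,D_su)+3\lambda\int(d_s+K)(C_su)^2\lesssim s^{-3/2}w_s\,\ell .
\end{equation}
The symmetric kernel $G_s-\Gamma_s$ is nonnegative, so by the Perron--Frobenius theorem its operator norm is its largest eigenvalue. With Lemma~\ref{l:two}, \eqref{one} thus implies
\begin{equation}\label{two}
\|D_s\|_\op+\int(d_s+K)(C_su)^2\lesssim s^{-3/2}w_s\,\ell .
\end{equation}
Next take $e=e'=e_k$ and $R=(Y\Omega_k)^{128}$. This gives $(e_k,Q_se_k)\lesssim|m_s|^2+\log(Y\Omega_k)$, whence
\begin{equation}\label{three}
\int(d_s+K)=K+\sum_k\frac{(e_k,Q_se_k)}{(\Omega_k^2+s)^2}\lesssim w_s\,\ell .
\end{equation}

\smallskip
\emph{Step 3, Closing the estimate.}
Let $|u|=|\Omega^2e|=1$. Apply \eqref{ric2} with $R=Y^{128}$ to $(u,\Xi_se)=(C_su,Q_se)$. By \eqref{two}, \eqref{three} and the Cauchy--Schwarz inequality, $|(C_su,d_se)|\lesssim s^{-3/4}w_s\ell$.

We also have $|\Xi_rC_su|\le\frac rs\|D_r\|_\op$ and $|\Xi_re|\le2r\|D_r\|_\op$. Since \eqref{two} holds at every scale and every field, the integral in \eqref{ric2} is $O(s^{-1}w_s^2\log^3Y)$. Altogether
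\[
|\Xi_se-C_s(q_se)|\lesssim s^{-3/4}w_s^2\log^3(Xsw_s)\lesssim s^{-5/8}w_s^3\log^3X .
\]
Thus $X\lesssim\log^3X$, that is $X\lesssim1$. Estimates \eqref{two} and \eqref{HS} give \eqref{D}.
\end{proof}

We record three consequences. First, if $r\ge s_0$ and $e=P_{\sqrt r}\,e$, then
\begin{equation}\label{Xilow}
|\Xi_re|\lesssim r^{-1/2}\,w_r\log r\ |e| .
\end{equation}
From now on the localization starts at $(0,0)$. By the Burkholder--Davis--Gundy inequality, for the same $e$ and $r\le r'\le2r$,
\begin{equation}\label{incr}
\|(\cN_{r'}-\cN_r,e)\|_p\lesssim(p\log r)^{K_0}\Big(\frac{r'-r}r\Big)^{1/2}|e| .
\end{equation}
Finally let $\hat m_s=C_sy_s$. Since $\cN_0=0$ by parity, $\hat m_s-m_s=C_s\cN_s=\int_0^sC_sC_r^{-1}D_r\,dW_r$. From \eqref{D} and \eqref{lin} we get
\begin{equation}\label{mhat}
|\hat m_s-m_s|=|C_s\cN_s|\prec s^{1/8},\qquad \|(u,\hat m_s)\|_p\lesssim\sqrt p\,\big(u,(C_0-C_s)u\big)^{1/2}.
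\end{equation}

Averaging out the observation noise, we define functions of $\phi$ alone,
\[
\bN_s=\E[\cN_s\,|\,\phi],\qquad Z_s=\bN_{2s}-\bN_s,\qquad\text{so that}\qquad \cN=\bN_R+\sum_{r\in2^{\N}R}Z_r .
\]

\section{Free waves}\label{s:free}

Here we approximate $Z_s$ by a cubic polynomial and average the latter along the linear wave flow. In this section and the next, $s$ is large and $e=e_k$ with $\Omega_k\le s^{1/4}$. The symbol $\prec$ may also hide a factor $\Omega_k^{K_0}$. We fix
\[
\theta=\tfrac1{100},\qquad N=s^{1/2+\theta},\qquad T=s^{-1/2+\theta/4},\qquad s_1=s^{1-2\theta}.
\]
These are a frequency cut-off, an averaging time and a slightly coarser scale.

Let $J=sC_sP_N$ and $J'=2sC_{2s}P_N$. With Wick powers taken relative to the covariance $C_0$, we define
\[
\fc(\phi)=\lambda\big(e,\ \wick{(J'\phi)^3}-\wick{(J\phi)^3}\big).
\]

\begin{lemma}\label{l:cubic}
One has $|\nabla((Z_s,e)-\fc)|\prec s^{1/2-3\theta/2}$.
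\end{lemma}

\begin{proof}
By \eqref{ibp}, $\nabla(\bN_s,e)=s\,\E[\Xi_se|\phi]$. Apply \eqref{Xi}, then replace $m_s$ by $\hat m_s$ using \eqref{sq} and \eqref{mhat}. A direct computation gives $\E[\hat m_s^2-c_s|\phi]=\wick{(sC_s\phi)^2}$. Therefore
\[
\big|\nabla(\bN_s,e)-3\lambda\,sC_s\big(e\,\wick{(sC_s\phi)^2}\big)\big|\prec s^{7/16}.
\]
Now $\|sC_s-J\|_\op\le s^{-2\theta}$ and $\tr\big((sC_s-J)^2C_0\big)\lesssim s^{1/2-3\theta}$. By \eqref{lin}, replacing $sC_s$ by $J$ costs $s^{1/2-3\theta/2}$. The same holds at scale $2s$.
\end{proof}

Let $\phi^t=\cos(t\Omega)\phi+\Omega^{-1}\sin(t\Omega)v$ be the free wave, and set
\[
\Phi=-\int_0^T\Big(1-\frac tT\Big)\fc(\phi^t)\,dt,\qquad \fr=\frac1T\int_0^T\fc(\phi^t)\,dt,\qquad V=A\Phi=P_NV .
\]
The generator of the free flow is $B+(\cN,A)$. An integration by parts in $t$ gives
\begin{equation}\label{normal}
B\Phi=\fc-\fr-(\cN,V).
\end{equation}
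The field $\phi^t$ satisfies \eqref{lin}. Bernstein's inequality from $L^q$ to $L^\infty$, with $q\sim\log s$, shows that $J\phi^t$ and $J'\phi^t$ are $\prec s^{1/4}$ in $L^\infty$. Since $\|\Omega^{-1}\sin(t\Omega)\|_\op\le T$ for $t\le T$,
\begin{equation}\label{V}
|V|\prec s^{-1/2+\theta/2},\qquad \|\nabla V\|_\op+T^{-1}\|AV\|_\op\prec s^{-3/4+\theta/2}.
\end{equation}
In what follows, note that $\E_{s_1}$ also integrates the variable $v$.

\begin{proposition}\label{p:free}
One has $\fr-\E_{s_1}\fr\prec s^{-\theta/128}$ and $\Phi\prec s^{-3\theta/4}$.
\end{proposition}

\begin{proof}
\emph{Step 1, Concentration of polynomials.}
Let $\sM=s_1+\min(\Omega^2,N^2)$ and $\mathcal D=(\sM^{-1/2}\nabla,A)$. We claim that any polynomial $Y(\phi,v)$ of degree at most three satisfies
\begin{equation}\label{conc}
\big(\E_{s_1}|Y-\E_{s_1}Y|^p\big)^{1/p}\lesssim p^{3/2}\sum_{i=1}^3\big|\E_{s_1}\mathcal D^iY\big| .
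\end{equation}
Let $z=\phi+N^{-1}\xi$, with $\xi\sim\cM$ independent. By \eqref{hess}, the conditional law of $z$ has a potential with Hessian $\gtrsim\sM$. So $(z,v)$ satisfies a logarithmic Sobolev inequality for the gradient $\mathcal D$. Using the analogue of \eqref{lp} three times, as in \cite{AW}, we get \eqref{conc} for polynomials in $(z,v)$.

By the backward heat flow, $Y=\E[\widetilde Y(z,v)|\phi,v]$ for some polynomial $\widetilde Y$ of degree at most three. The derivatives of $Y$ and $\widetilde Y$ are related in the same way. Jensen's inequality proves the claim.

\smallskip
\emph{Step 2, First and second derivatives.}
Fix $t\le T$ and let $Y=\fc(\phi^t)$. As $T^2s_1\le1$, we have $|\Omega_l^{-1}\sin(t\Omega_l)|\lesssim(s_1+\Omega_l^2)^{-1/2}$. It is thus enough to bound
\[
I_1=\big|\sM^{-1/2}\,\E_{s_1}(\nabla\fc)(\phi^t)\big|,\qquad I_2=\big|\sM^{-1/2}\,\E_{s_1}(\nabla^2\fc)(\phi^t)\,\sM^{-1/2}\big| .
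\]
Put $u=\cos(t\Omega)\hat m_{s_1}$. By \eqref{mhat}, \eqref{sq} and the bound $N^3\|D_{s_1}\|_\op\prec s^{6\theta}$,
\begin{gather*}
|\E_{s_1}J\phi^t-Ju|\prec s^{1/8},\\
\big|\E_{s_1}\wick{(J\phi^t)^2}-(Ju)^2+\tr\big(J^2\cos^2(t\Omega)(C_0-C_{s_1})\big)\big|\prec s^{7/16},
\end{gather*}
and likewise for $J'$.

The difference $\dot J=J'-J$ satisfies $0\le\dot J\le\min(1,\Omega^2/s)$. Hence $\|\sM^{-1/2}\dot J\|_\op\lesssim s^{-1/2}$ and $\tr(\dot J(C_0-C_{s_1}))\lesssim s_1s^{-1/2}$. At each point, \eqref{mhat} gives $Ju,J'u\prec s_1^{1/4}$ and $\dot Ju\prec s_1^{1/2}s^{-1/4}$. When the difference defining $\fc$ is expanded, each term contains a factor $\dot J$. Thus
\[
I_1\prec s^{-1/2}s_1^{1/2}+s_1^{-1/2}\big(s_1^{3/4}s^{-1/4}+s^{7/16}\big)\lesssim s^{-\theta/2}.
\]
For Fourier multipliers $F,F'$ and a function $u'$, the Cauchy--Schwarz inequality gives $|Fu'F'|\le|u'|\,|F^2|^{1/2}|F'^2|^{1/2}$. Since $|P_N\sM^{-1}|\lesssim s_1^{-1/4}$ and $|\dot J^2\sM^{-1}|\lesssim s^{-1/4}$,
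\[
I_2\prec s_1^{1/4}\,s_1^{-1/8}s^{-1/8}+\big(s_1^{1/2}s^{-1/4}+s^{1/8}\big)s_1^{-1/4}\lesssim s^{-\theta/4}.
\]

\smallskip
\emph{Step 3, Resonances.}
The third derivative is deterministic. For a triple $(k_1,k_2,k_3)$ write $\Omega_i=\Omega_{k_i}$, let $L$ be the dyadic size of $\max\Omega_i$, and set $\varpi=\min|\Omega_1\pm\Omega_2\pm\Omega_3|$. Expanding in complex exponentials,
\[
|\mathcal D^3\fr|^2\lesssim\sum_{k_1+k_2+k_3=\pm k}\ \min\Big(\frac{L^2}s,\frac s{L^2}\Big)^2\ \frac{\min(1,(T\varpi)^{-2})}{\Omega_1^2\,\Omega_2^2\,\Omega_3^2}\,.
\]
The same bound without the factor involving $\varpi$ holds for $\fc(\phi^t)$.

Triples with $L\le10\,\Omega_k$ contribute $O(\Omega_k^{10}s^{-2})$. For the others the two largest frequencies are comparable. So, for given $L$ and $\eta>0$, the sum of $(\Omega_1\Omega_2\Omega_3)^{-2}$ over triples with $\min\Omega_i\le\eta L$ is $O(\eta)$. In particular $|\mathcal D^3\fc(\phi^t)|\prec1$.

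Now take $\eta=s^{-\theta/64}$. Up to an error $O(\eta)$ we may keep only the triples such that
\[
L\ge\eta\sqrt s,\qquad \min\Omega_i\ge\eta L,\qquad \varpi\le(\eta T)^{-1}\le\eta^{14}L .
\]
Assume that $\Omega_3$ is the largest, so that $\varpi=|\Omega_1+\Omega_2-\Omega_3|$. Let $\hat k_i\in\R_+^3$ have coordinates $\frac2\eps|\sin(\pi\eps k_{i,\nu})|$, $\nu=1,2,3$. Then $\Omega_i^2=1+|\hat k_i|^2$, and $\hat k_3\le\hat k_1+\hat k_2+\hat k$ coordinate by coordinate. It follows that
\[
|\hat k_1|+|\hat k_2|-|\hat k_1+\hat k_2|\le\varpi+\Omega_k+1\lesssim\eta^{14}L,\qquad\text{hence}\qquad|\hat k_1\wedge\hat k_2|\lesssim\eta^7L^2 .
\]
Fix $k_1$, and an index $\nu$ with $\hat k_{1,\nu}\gtrsim\eta L$. Once $k_{2,\nu}$ is chosen, each other coordinate of $\hat k_2$ lies in an interval of length $O(\eta^6L)$. For $0\le x'\le x\le1$ one has $\arcsin x-\arcsin x'\lesssim\sqrt{x(x-x')}$. So this leaves $O(1+\eta^3L)$ values for the corresponding coordinate of $k_2$.

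There are thus $O(\eta^3L^6)$ remaining triples of size $L$, each with $(\Omega_1\Omega_2\Omega_3)^{-2}\lesssim\eta^{-2}L^{-6}$. We conclude that $|\mathcal D^3\fr|^2\prec\eta$. With Steps 1 and 2 this proves the first estimate.

\smallskip
\emph{Step 4, The corrector.}
The previous steps also give $\Phi-\E_{s_1}\Phi\prec T$. View $\E_{s_1}\Phi$ as a function of $y_{s_1}/s_1$. Its gradient is $s_1\Cov_{s_1}(\Phi,\phi)$, which is $\prec\sqrt{s_1}\,T$ by Proposition~\ref{p:tilt}(1). Its mean is zero by parity. The law of $y_{s_1}/s_1$ satisfies a logarithmic Sobolev inequality with constant $O(1)$, as the convolution of $\mu$ with a Gaussian. Hence $\E_{s_1}\Phi\prec\sqrt{s_1}\,T=s^{-3\theta/4}$.
\end{proof}

\section{Time averages of the force}\label{s:time}

Let $(\phi_t,v_t)$ be the stationary solution of \eqref{sde} with $\tau=1$. For a function $Y(\phi,v)$ we set
\[
\av{Y}_p=\sup_{0\le t\le1}\Big\|\int_0^tY(\phi_{t'},v_{t'})\,dt'\Big\|_p\ \le\ \|Y\|_p .
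\]
The next estimate is in the spirit of the Boltzmann--Gibbs principle of \cite{GJ}. The gain comes from multilinear oscillations of waves, as in \cite{GKO,BDNY}.

\begin{proposition}\label{p:time}
There exist positive $\beta$, $\kappa$ and $s_*$, independent of $\eps$, such that
\begin{equation}\label{claim}
\av{(Z_s,e_k)}_p\le s^{-\beta}\qquad\text{whenever }s\ge s_*,\quad 2\le p\le s^\kappa,\quad \Omega_k\le s^\kappa .
\end{equation}
\end{proposition}

\begin{proof}
We take $\beta=\theta/256$. We shall choose $\kappa\le1/4$, then an exponent $\gamma\ge1/\kappa$, then $s_*$. Multiplicative constants may depend on $\gamma$, but the exponents $K_0$ do not.

For fixed $\eps$, \eqref{lp} gives $\|\cN-\cN_s\|_p\le K_\eps\,p^{3/2}s^{-1/2}$. So \eqref{claim} holds above a threshold depending on $\eps$. By downward induction, it suffices to prove \eqref{claim} at a scale $s\ge s_*$ when it is known at all scales $r\ge R:=s^\gamma$. At those scales it applies to moments of order $4p$ and to all modes with $\Omega_l\le N$.

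Let $\sigma=s^{7/4}$. By \eqref{normal},
\begin{equation}\label{split}
(Z_s,e)=B\Phi+Y_1+Y_2+Y_3,
\end{equation}
where
\[
Y_1=(Z_s,e)-\fc+\fr+(\bN_\sigma,V),\qquad Y_2=(\bN_R-\bN_\sigma,V),\qquad Y_3=\sum_{r\in2^\N R}(Z_r,V).
\]
From \eqref{incr}, and from \eqref{mhat} at scale $N^2$, we have for $N^2\le r,r'\le R$
\begin{equation}\label{crude}
|P_N(\cN_{r'}-\cN_r)|\prec N^{3/2},\qquad|P_N\bN_r|\prec N^{9/4}.
\end{equation}

\smallskip
\emph{Step 1, The term $B\Phi$.}
By It\^o's formula, $\int_0^tB\Phi$ is the sum of the increment of $\Phi$, of $\int_0^tA^*A\Phi$, and of a martingale with bracket $2\int_0^t|V|^2$. Since $\Phi$ is cubic in $v$, Gaussian hypercontractivity bounds $\|A^*A\Phi\|_p$ by $Kp^{3/2}\|V\|_p$. By \eqref{V} and Proposition~\ref{p:free}, $\int_0^tB\Phi\prec s^{-3\theta/4}$ for $t\leq1$.

\smallskip
\emph{Step 2, Intermediate scales.}
We have $Y_2=\E[(\cN_R-\cN_\sigma,V)|\phi,v]$. Let $V'=\E[V|y_\sigma,v]$. The quantity $(\cN_R-\cN_\sigma,V')$ is a stochastic integral, which is $\prec s^{-1/2+\theta/2}$ by \eqref{Xilow} and \eqref{V}. Since $|\nabla V|\lesssim N^{3/2}\|\nabla V\|_\op$, estimates \eqref{lp} and \eqref{crude} give
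\[
(\cN_R-\cN_\sigma,V-V')\prec N^3\sigma^{-1/2}s^{-3/4+\theta/2}=s^{-1/8+7\theta/2}.
\]
Thus $Y_2\prec s^{-\theta}$.

\smallskip
\emph{Step 3, Fine scales.}
For $\Omega_l\le N$ and $t\le1$, the induction hypothesis and \eqref{incr} give
\[
\sum_{r\in2^\N R}\Big\|\int_0^t(Z_r,e_l)\Big\|_{4p}\lesssim\sum_{r\in2^\N R}\min\big(t\,(p\log r)^{K_0},r^{-\beta}\big)\lesssim s^{K_0}\sqrt t .
\]
With \eqref{crude} and \eqref{sde}, the increments of $(P_N\phi_t,P_Nv_t)$ over a time $t$ are $O(s^{K_0}\sqrt t)$ in $L^{4p}$. The function $V_l=(V,e_l)$ is quadratic in these variables, with coefficients $O(s^{K_0})$. Its increments are therefore $O(s^{K_0}\sqrt t)$ in $L^{2p}$. Freezing $V_l$ on intervals of length $\delta=r^{-\beta/2}$, we find
\[
\av{(Z_r,e_l)V_l}_p\lesssim s^{K_0}\big(\sqrt\delta\,\log^{K_0}r+\delta^{-1}r^{-\beta}\big)\lesssim s^{K_0}r^{-\beta/5}.
\]
Summing over $l$ and $r$, we get $\av{Y_3}_p\lesssim s^{-1}$ if $\gamma$ is large enough.

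\smallskip
\emph{Step 4, Fluctuations of $Y_1$.}
By \eqref{Xilow}, $\|\nabla P_N\bN_\sigma\|_\op\prec\sqrt\sigma$. Together with \eqref{V} and \eqref{crude}, this gives
\[
|\nabla(\bN_\sigma,V)|+T^{-1}|A(\bN_\sigma,V)|\prec s^{3/8+3\theta}.
\]
Apply \eqref{lp} under $\mu_{s_1,y}\otimes\cM$, for which the gradient is $(s_1^{-1/2}\nabla,A)$, to this term and to the term of Lemma~\ref{l:cubic}. Their fluctuations are $\prec s^{-\theta/2}$. Proposition~\ref{p:free} handles $\fr$, and so $Y_1-\E_{s_1}Y_1\prec s^{-\theta/128}$.

\smallskip
\emph{Step 5, Conditional means.}
We read $\E_{s_1}Y_1$ from \eqref{split}, by estimating the conditional means of all other terms. Step 2 takes care of $Y_2$.

The $v$-average of $B\Phi$ is $-\nabla^*\overline V$, where $\overline V=\int V\,d\cM$. Integrating by parts under $\mu_{s_1,y}$, we get $\E_{s_1}B\Phi=-\E_{s_1}(\overline V,\xi_{s_1})$. As $\xi_{s_1}$ is independent of $\phi$, this is $\prec\sqrt{s_1}\,s^{-1/2+\theta/2}=s^{-\theta/2}$.

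For the two remaining terms we claim that, if $r\ge\max(s_1,\Omega_l^2)$, any $Y(\phi,v)$ satisfies
\begin{equation}\label{mean}
\big\|\E_{s_1}[(Z_r,e_l)Y]\big\|_p\lesssim(p\log r)^{K_0}\,r^{-1/2}\big(\sqrt{s_1}\,\|Y\|_{2p}+\|\nabla Y\|_{2p}\big).
\end{equation}
Indeed, let $\cN'_r=\E[\cN|\,y_{s_1+r}-y_{s_1}]$. Given $\phi$, this observation is independent of $(y_{r'})_{r'\le s_1}$. So $Z_r$ may be replaced by $\cN'_{2r}-\cN'_r$ in \eqref{mean}. The pair $(\cN'_r,\cN_{s_1+r})$ has the law of $(\cN_r,\cN_{s_1+r})$. By \eqref{incr} we may then replace $\cN'_{2r}-\cN'_r$ by $\cN_{s_1+2r}-\cN_{s_1+r}$, at the cost of the first term of \eqref{mean}. This is a martingale increment, so $Y$ may be replaced by $Y-\E[Y|y_{s_1+r},v]$. Now \eqref{lp} gives the second term.

Taking $Y=1$ yields $\E_{s_1}(Z_s,e)\prec s^{-\theta}$. Taking $Y=V_l$ yields $\E_{s_1}Y_3\prec s^{-1}$ for large $\gamma$. Hence $\E_{s_1}Y_1\prec s^{-\theta/2}$.

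\smallskip
Collecting the five steps,
\[
\av{(Z_s,e)}_p\le K\,(p\,\Omega_k\log s)^{K_0}s^{-2\beta}.
\]
This is at most $s^{-\beta}$ if $2K_0\kappa<\beta$ and $s_*$ is large.
\end{proof}

\section{The momentum equation}\label{s:momentum}

Let $\sL=\nabla^*\nabla$ act on functions of $\phi$ with zero mean. By Proposition~\ref{p:tilt}, $\sL\gtrsim1$. We set
\[
\|u\|_{-1}=\|\sL^{-1/2}u\|,\qquad \cE_\Lambda(u)=\big\|\min(1,\sL/\Lambda)^{1/2}u\big\| .
\]
In this section $\|\cdot\|$ also denotes the $L^2$ norm of random variables. For large $\Lambda$ we redefine $N$ and $\sigma$, and introduce the blurred field $\zeta$, by
\[
\Lambda=N^{19/10},\qquad\sigma=N^{11/5},\qquad z=y_\sigma/\sigma,\qquad\zeta=P_Nz,\qquad\tilde u=\E[u|\zeta].
\]
These exponents are chosen so that the static errors below have size $N^{9/10}$, up to logarithms. The point is that $N^{9/10}=\Lambda^{9/19}\ll\Lambda^{12/25}\ll\Lambda^{1/2}$.

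Estimate \eqref{hess} with $s=0$ has two consequences. First, given $\zeta$, the law of $z-\zeta$ has a potential with Hessian at least $N^2/5$. Second, by Pr\'ekopa's theorem applied to $U_\sigma+K\sqrt\sigma|\zeta|^2$, the density $e^{-U_*}$ of $\zeta$ satisfies
\begin{equation}\label{Ustar}
\Hess U_*=\sigma-\sigma^2\Cov(P_N\phi\,|\,\zeta)\ \ge\ -K\sqrt\sigma .
\end{equation}

\begin{lemma}[Large fields]\label{l:cut}
There are a function $\chi(\zeta)\in[0,1]$ and a closed set $\cB$ of values of $\zeta$ such that
\begin{enumerate}
\item $\chi=1$ outside $\cB$, and $|\nabla\chi|\lesssim N^{9/10}$;
\item on the support of $\chi$, $|\zeta|^2\lesssim\Lambda$ and $\E[w_\sigma^2|\zeta]\lesssim\Lambda^2/\sigma$;
\item $\|u-\tilde u\|+\|\mathbf 1_\cB u\|\lesssim\cE_\Lambda(u)$ for every $u(\phi)$ with zero mean.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi(z)=\|m_\sigma\|_*+|\zeta|$ and $\Theta=\E[\Psi|\zeta]$. Since $\nabla_zm_\sigma=\sigma\Gamma_\sigma$, Proposition~\ref{p:tilt}(1) shows that $\Psi$ is $O(\sigma^{3/4})$-Lipschitz. Given $\zeta$, $\Psi-\Theta$ is therefore subgaussian at scale $\sigma^{3/4}/N\ll\sqrt\Lambda$. Moreover
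\[
\nabla\Theta=\E[P_N\nabla\Psi|\zeta]-\Cov(\Psi,P_N\nabla U_\sigma|\zeta)=O\big(\sigma^{3/4}(1+\sigma/N^2)\big)=O(N^{37/20}).
\]
Take for $\chi$ a fixed Lipschitz function of $\Theta/\sqrt\Lambda$, equal to $1$ below $4$ and to $0$ above $5$. Let $\cB=\{\Theta\ge4\sqrt\Lambda\}$. This gives (1) and (2).

The left-hand side of (3) is at most $2\|u\|$. After a spectral splitting, it suffices to bound it by $K\Lambda^{-1/2}\|\nabla u\|$. By Proposition~\ref{p:tilt}, $\|u-\E_\sigma u\|\lesssim\sigma^{-1/2}\|\nabla u\|$, and $\nabla_z\E_\sigma u=\sigma\Cov_\sigma(u,\phi)$ has norm $O(\|\nabla u\|)$. The Poincar\'e inequality given $\zeta$ then yields $\|u-\tilde u\|\lesssim N^{-1}\|\nabla u\|$.

On $\cB$ the event $\cB'=\{\Psi\ge3\sqrt\Lambda\}$ has conditional probability at least $1/2$. Thus $\|\mathbf 1_\cB\tilde u\|\le\sqrt2\|\mathbf 1_{\cB'}\tilde u\|$, and it remains to bound $\|\mathbf 1_{\cB'}u\|$.

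Let $r_i=2^{-i}\sigma$ for $0\le i\le I$, where $r_I\in[1,2)$, and let $r_{I+1}=0$. Put
\[
Y_i=\Big(\|m_{r_i}-m_{r_{i+1}}\|_*-\frac{\sqrt\Lambda}{I+1}\Big)_+,\qquad Y'=(|\zeta|-\sqrt\Lambda)_+ .
\]
On $\cB'$ we have $Y'+\sum_iY_i\ge\sqrt\Lambda$. By \eqref{orl}, $\E_{r_{i+1}}\exp(Y_i^2/(K\sqrt{r_i}))\le1+\sigma^{-2}$. The entropy inequality and Proposition~\ref{p:tilt}(2) at scale $r_{i+1}$ give
\[
\|Y_iu\|\lesssim r_i^{-1/4}\|\nabla u\|+\sigma^{-1/2}\|u\| .
\]
Finally $\E|\zeta|^2\lesssim N$, so $\E\exp(Y'^2/K)\le2$ by concentration. In the same way we get $\|Y'u\|\lesssim\|\nabla u\|+\|u\|$. Summing these bounds and using $\|u\|\lesssim\|\nabla u\|$ proves (3).
\end{proof}

We can now build the cross term attached to the scale $\Lambda$. The construction is linear in $u$, so we may argue with real functions.

\begin{proposition}\label{p:one}
For large $\Lambda$ and any $u\in H^1(\mu)$ with zero mean, there is a vector field $\bF(\phi)$ with the following properties, where $\mathsf n=\|u\|+\Lambda^{12/25}\|u\|_{-1}$.
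\begin{enumerate}
\item $\|\bF\|\le\|u\|_{-1}$ and $\|\nabla\bF\|\lesssim\mathsf n$.
\item For every vector field $F'(\phi)$, $|\langle\nabla\bF,\nabla F'\rangle|\lesssim\Lambda\,\mathsf n\,\|F'\|^{1/2}\|\nabla F'\|^{1/2}$.
\item If $h$ solves \eqref{res} with $\omega^2\le\Lambda$, then
\[
\begin{aligned}
|\langle n,u\rangle-\langle\bS,\nabla\bF\rangle|\ \lesssim\ {}&(1+|\omega|)\,\fd\,\|u\|_{-1}+\Lambda^{-1}(\|h\|+\fd)\|u\|\\
&+\cE_\Lambda(n)\big(\Lambda^{-1/2}\|\nabla u\|+\Lambda^{12/25}\|u\|_{-1}\big).
\end{aligned}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1, Construction.}
The law of $\zeta$ satisfies a Poincar\'e inequality. So we may solve $-\Delta_\zeta\psi+(\nabla U_*,\nabla\psi)=\tilde u$ on the range of $P_N$. We have $\|\nabla\psi\|^2=\langle u,\E[\psi|\phi]\rangle\le\|u\|_{-1}\|\nabla\psi\|$. Bochner's formula and \eqref{Ustar} give
\[
\|\nabla^2\psi\|^2\le\|u\|^2+K\sqrt\sigma\,\|u\|_{-1}^2 .
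\]
Set $F=\chi\nabla\psi$ and $\bF=\E[F|\phi]$. Then $\|F\|\le\|u\|_{-1}$, $\|\nabla F\|\lesssim\mathsf n$ and $\nabla\bF=\E[\nabla F|\phi]$. This proves (1).

\smallskip
\emph{Step 2, Regularity.}
Let $F_l$ and $F'_l$ be the Fourier components of $F$ and $F'$. Integrating by parts under $\mu_{\sigma,y}$,
\[
\E(\nabla F_l,\nabla F'_l)=\E\big[F'_l\,(\nabla F_l,C_\sigma^{-1}(\phi-m_\sigma))\big]+\sum_{r\in2^\N\sigma}\E\big[F'_l\,(\nabla F_l,\cN_{2r}-\cN_r)\big].
\]
In each term we may replace $F'_l$ by $F'_l-\E_rF'_l$, with $r=\sigma$ in the first one. By \eqref{lp}, the norm of this function is $O(r^{-1/4}\|F'_l\|^{1/2}\|\nabla F'_l\|^{1/2})$. The other factor has norm $O(\sqrt\sigma\log r\,\|\nabla F_l\|)$, by Proposition~\ref{p:tilt}, \eqref{Xilow} and Lemma~\ref{l:cut}(2). Summing over $r$ and $l$ gives (2).

\smallskip
\emph{Step 3, Static errors.}
By \eqref{cross}, it remains to compare $\langle n,u\rangle$ with $\langle n,\nabla^*\bF\rangle$. Since $\nabla U_*=\E[P_N\nabla U|\zeta]$,
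\[
\begin{aligned}
\langle n,u-\nabla^*\bF\rangle={}&\E[(n-\tilde n)(u-\tilde u)]+\E[n(1-\chi)\tilde u]+\E[n(\nabla\chi,\nabla\psi)]\\
&-\E\big[n\,(F,\nabla U-\E[\nabla U|\zeta])\big].
\end{aligned}
\]
By Lemma~\ref{l:cut}, the first three terms are bounded by $K\cE_\Lambda(n)(\Lambda^{-1/2}\|\nabla u\|+N^{9/10}\|u\|_{-1})$.

For the last term let $R=N^{\gamma'}$, with a large exponent $\gamma'$ fixed in Step 4. We write
\[
\nabla U=\Omega^2\phi+\cN_\sigma+(\cN_R-\cN_\sigma)+(\cN-\cN_R).
\]
Pair the first three pieces with $F$. On the support of $\chi$, their variances given $\zeta$ are bounded by $K|F|^2$ times, respectively,
\[
\frac{N^4}\sigma,\qquad\frac{\sigma\log^2\sigma}{N^2}\,\E[w_\sigma^2|\zeta],\qquad\log^3R\ \E[w_\sigma^2|\zeta].
\]
The first bound comes from \eqref{Ustar}. The second comes from the Poincar\'e inequality given $\zeta$, the gradient in $z$ being $\sigma\Xi_\sigma F$. The third comes from \eqref{ibp} and \eqref{Xilow}. All three are $O(N^{9/5}\log^2N)$. Once centered, these pieces only see $n-\tilde n$. They contribute $O(\cE_\Lambda(n)\Lambda^{12/25}\|u\|_{-1})$.

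\smallskip
\emph{Step 4, The oscillating force.}
The last piece has zero mean given $\zeta$, so we must bound $\E[n(F,\cN-\cN_R)]$. On the support of $\chi$, Jensen's inequality shows that the law of $\phi$ given $\zeta$ has density at most $e^{K\sigma\Lambda}$ with respect to $\mu$. With $p=N^5$, it follows that on this support
\begin{equation}\label{prod}
\E[Y^2|\zeta]\lesssim\|Y\|_p^2\qquad\text{if $Y$ and $\zeta$ are independent given $\phi$.}
\end{equation}

Replace $P_N\xi_\sigma$ by an independent copy, and mark the resulting quantities by $\sharp$. Then $y_R^\sharp$ and $\zeta$ are independent given $\phi$. Hence
\[
\E[n(F,\cN-\cN_R)]=\E[n(F,\cN_R^\sharp-\cN_R)]+\sum_{r\in2^\N R}\langle h,\Upsilon_r\rangle,\qquad\Upsilon_r=(\bF,Z_r).
\]
On the support of $\chi$ we have $|y_R-y_R^\sharp|\le\varrho:=\sigma(K\sqrt\Lambda+|\zeta^\sharp|)$. By Proposition~\ref{p:tilt}(1), $w_R\lesssim w_R^\sharp\varrho^2$ along the segment joining these two fields. So \eqref{Xilow} gives
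\[
|(F,\cN_R^\sharp-\cN_R)|\lesssim|F|\,R^{-1/2}\log R\ w_R^\sharp\,\varrho^3 .
\]
By \eqref{prod}, the first term is $O(N^{K_0}R^{-1/3}\|h\|\|u\|)$.

For the other terms we use the dynamics. We have $\|e^{-tL_1}h-h\|\le t(|\omega|\|h\|+\fd)$ and $\langle e^{-tL_1}h,\Upsilon_r\rangle=\E[h(\phi_0,v_0)\Upsilon_r(\phi_t)]$. Averaging over $t\in[0,\delta]$,
\[
|\langle h,\Upsilon_r\rangle|\le\delta\,(|\omega|\|h\|+\fd)\,\|\Upsilon_r\|+\|h\|\,\Big\|\frac1\delta\int_0^\delta\Upsilon_r(\phi_t)\,dt\Big\| .
\]
Write $\bF(\phi_t)=\bF(\phi_0)+\int_0^t\nabla\bF(\phi_{t'})P_Nv_{t'}\,dt'$. Apply \eqref{prod} with an independent blurring of $\phi_{t'}$. It shows that any functional $Y$ of the trajectory satisfies
\[
\|\bF(\phi_{t'})Y\|+\|\nabla\bF(\phi_{t'})Y\|\lesssim\mathsf n\,\|Y\|_p .
\]
If $\gamma'\kappa\ge5$, Proposition~\ref{p:time} applies to every component of $P_NZ_r$ with this $p$. Together with \eqref{incr}, it yields for $\delta\leq1$
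\[
|\langle h,\Upsilon_r\rangle|\lesssim N^{K_0}\big(\delta\log^{K_0}r+\delta^{-1}r^{-\beta}\big)(\|h\|+\fd)\,\|u\| .
\]
Take $\delta=r^{-\beta/2}$ and sum over $r$. For $\gamma'$ large, this step contributes $O(\Lambda^{-1}(\|h\|+\fd)\|u\|)$, and (3) is proved.
\end{proof}

\section{The regime of unit damping}\label{s:unit}

\begin{proposition}[$\tau=1$]\label{p:unit}
Solutions of \eqref{res} satisfy $\|h\|\lesssim\|f\|$.
\end{proposition}

\begin{proof}
Let $\alpha_1$ be large, $\alpha_{i+1}=\alpha_i^{101/100}$ and $\Lambda_i=\alpha_i^{102/100}$. We decompose $n=n_\flat+\sum_{i\ge0}n_i$ along the spectrum of $\sL$. The piece $n_\flat$ corresponds to $[0,\omega^2]$. The rest of the spectrum is divided between $[0,\alpha_1)$ for $n_0$ and $[\alpha_i,\alpha_{i+1})$ for $n_i$, $i\ge1$. Until $\alpha_1$ is fixed, constants do not depend on it.

\smallskip
\emph{Step 1, The continuity equation.}
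Testing the first equation of \eqref{moments} against $n_\flat$ gives $|\omega|\|n_\flat\|\le|\omega|\|j\|+\|f\|$. Since $n_\flat=0$ unless $|\omega|\gtrsim1$, we get $\|n_\flat\|\lesssim\fd$.

\smallskip
\emph{Step 2, High bands.}
Consider the indices $i\ge1$ for which $n_i\ne0$. They satisfy $\omega^2<\alpha_{i+1}\le\Lambda_i$. Let $\bF_i$ be given by Proposition~\ref{p:one} for $u=n_i$ and $\Lambda=\Lambda_i$. We have
\[
\|n_i\|_{-1}\le\max(\alpha_i,\omega^2)^{-1/2}\|n_i\|,\qquad\Lambda_i^{-1/2}\|\nabla n_i\|+\Lambda_i^{12/25}\|n_i\|_{-1}\le2\alpha_i^{-1/200}\|n_i\| .
\]
By parts (1) and (2) of that proposition, for $i\le i'$,
\[
|\langle\nabla\bF_i,\nabla\bF_{i'}\rangle|\lesssim\min\big(1,\Lambda_i\,\alpha_{i'}^{-1/4}\big)\|n_i\|\|n_{i'}\| .
\]
By Schur's test, the Gram matrix of the tensors $\nabla\bF_i/\|n_i\|$ is bounded on $\ell^2$. Hence
\[
\sum_i\frac{|\langle\bS,\nabla\bF_i\rangle|^2}{\|n_i\|^2}\lesssim\|\bS\|^2\lesssim\fd^2 .
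\]
The numbers $(1+|\omega|)\max(\alpha_i,\omega^2)^{-1/2}$ have a bounded sum over our indices. Part (3) therefore gives
\begin{equation}\label{bands}
\|n_i\|\lesssim\fd_i+\Lambda_i^{-1}\|h\|+\alpha_i^{-1/200}\,\cE_{\Lambda_i}(n),\qquad\text{with}\quad\sum_i\fd_i^2\lesssim\fd^2 .
\end{equation}
We draw two conclusions. Since $\cE_{\Lambda_i}(n)\le\|h\|$, for $\alpha_1$ large
\begin{equation}\label{high}
\Big\|\sum_{i\ge1}n_i\Big\|\le K\fd+\tfrac14\|h\| .
\end{equation}
Moreover, for any $\Lambda\ge1$ we have $\min(1,\Lambda_i/\Lambda)^{1/2}\cE_{\Lambda_i}(n)\le\cE_\Lambda(n)$. Multiplying \eqref{bands} by this minimum and summing squares, we find
\[
\cE_\Lambda(n)\lesssim\fd+(\alpha_1/\Lambda)^{1/2}\|h\|+\alpha_1^{-1/200}\cE_\Lambda(n).
\]
We now fix $\alpha_1$ so large that \eqref{high} holds and that the last term is absorbed. Thus
\begin{equation}\label{reg}
\cE_\Lambda(n)\lesssim\fd+\Lambda^{-1/2}\|h\|\qquad\text{for all }\Lambda\ge1 .
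\end{equation}

\smallskip
\emph{Step 3, The lowest band.}
If $n_0\ne0$ then $\omega^2<\alpha_1$. Apply Proposition~\ref{p:one} to $u=n_0$, with a large $\Lambda\ge\alpha_1$ still to be chosen. By \eqref{reg},
\[
\|n_0\|\lesssim\Lambda^{12/25}\big(\fd+\cE_\Lambda(n)\big)+\Lambda^{-1}\|h\|\lesssim\Lambda^{12/25}\,\fd+\Lambda^{-1/50}\|h\| .
\]
We fix $\Lambda$ so that $\|n_0\|\le K\fd+\frac14\|h\|$. With Step 1, \eqref{high} and $\|h-n\|\le\fd$, this gives $\|h\|\lesssim\fd$. Finally $\|Ah\|^2=\operatorname{Re}\langle f,h\rangle$, and the proposition follows.
\end{proof}

\section{Weak damping, strong damping and continuum limits}

\noindent{\bf Proof of Theorem~\ref{main}.}
\emph{Step 1, Exponential decay.}
By Proposition~\ref{p:unit} and Wei's theorem, $L_1+i\omega$ has a uniformly bounded inverse on $\cH_0$. So has its adjoint. The identity $\|Ag\|^2=\operatorname{Re}\langle(L_1^*-i\omega)g,g\rangle$ then shows that $A(L_1^*-i\omega)^{-1}$ is uniformly bounded. By duality, so is $(L_1+i\omega)^{-1}A^*$.

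If $(L_\tau+i\omega)h=f$, then $(L_1+i\omega)h=f+(1-\frac1\tau)A^*Ah$ and $\|Ah\|^2\le\tau\|f\|\|h\|$. Therefore
\[
\|h\|\lesssim\|f\|+\big|1-\tfrac1\tau\big|\sqrt{\tau\|f\|\|h\|},\qquad\text{whence}\qquad\|h\|\lesssim\max(\tau,1/\tau)\,\|f\| .
\]
Wei's theorem gives the first assertion.

\smallskip
\emph{Step 2, Optimality.}
For $\tau\ge1$, let $h_0$ be the centered total energy $U+\frac12|v|^2$. Then $L_\tau h_0=\frac1\tau(|v|^2-\dim H)$. So $\|L_\tau h_0\|\le\frac2\tau\|h_0\|$, and $\|h(t)-h_0\|\le\frac{2t}\tau\|h_0\|$.

For $\tau\le1$, let $h_0=(\phi,1)$. By (F2) and Lemma~\ref{l:two}, $\|h_0\|^2=\int G_0\gtrsim1$. We use the forward-backward decomposition of Lyons and Zheng. Apply It\^o's formula to $(v,1)$ for the stationary process and for its time reversal, and add the results. This expresses $\frac2\tau\int_0^t(v_{t'},1)\,dt'$ as the sum of two variables of variance $2t/\tau$. Hence
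\[
\|h_0\|^2-\langle h(t),h_0\rangle=\tfrac12\,\E(\phi_t-\phi_0,1)^2\le\tau t,
\]
which completes the proof.\qed

\medskip
\noindent{\bf Proof of Corollary~\ref{cor}.}
Since $v_t$ has law $\cM$, we have $\|(\phi_t-\phi_{t'},e_k)\|_p\lesssim\sqrt p\,|t-t'|$ for every $k$. With \eqref{lin}, this bounds the field and its increments in $L^p$ with values in $H^{-7/4}(\T^3)$. Kolmogorov's criterion gives tightness.

On the lattice, the covariance bound follows from Theorem~\ref{main} and the Markov property. It passes to the limit when $Y_-$ and $Y_+$ are bounded continuous functions of the field at finitely many times. Such functions are dense in the corresponding $L^2$ spaces.\qed

\end{document}
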